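\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,latexsym}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{theorema}{Theorem A (Wolff)}
\newtheorem*{theoremb}{Theorem B (Banjade--Trent)}
\newtheorem*{proposition}{Proposition}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\db}{\bar{\partial}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Corona and Ideal Theorems for Dirichlet Spaces]
{Corona and Ideal Theorems for the Dirichlet Space of an Arbitrary
Riemann Surface or Plane Domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the corona theorem on every Riemann surface for the multiplier
algebra of the Dirichlet space and for the algebra of bounded analytic
functions with finite Dirichlet integral. On every plane domain we also
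prove Wolff's ideal theorem for these algebras, with the fourth power and
with bounds that do not depend on the domain.
\end{abstract}
\maketitle

Carleson's corona theorem [C] says that
$f_1,\dots,f_n\in H^\infty(\mathbb D)$ generate the unit ideal as soon as
$\sum|f_j|^2$ is bounded away from zero. Wolff (see [G]) found out what
survives without the lower bound. Write $F=(f_j)$ and
$|F|=(\sum|f_j|^2)^{1/2}$, and let $\mathcal I(F)$ be the ideal generated
by the $f_j$.

\begin{theorema}
If $H,f_1,\dots,f_n\in H^\infty(\mathbb D)$ and $|H|\le|F|$ on
$\mathbb D$, then $H^3\in\mathcal I(F)$.
\end{theorema}

This identifies the radical of every finitely generated ideal. Treil [T]
showed that the cube cannot be replaced by the square.

Away from the disk, even the corona theorem depends on the geometry. It
holds on finite Riemann surfaces (Alling [All]) and on finitely sheeted
disks (Hara and Nakai [HN]), but Cole constructed a Riemann surface on
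which it fails; see [Ga] and also [BD], [O]. For infinitely connected plane
domains the positive results, such as those of Behrens [Be] and of Garnett
and Jones [GJ], place conditions on the boundary.

The Dirichlet space gives rise to two Banach algebras: its multipliers and
its bounded elements. On the disk, the corona theorem for the first is due
to Tolokonnikov [To], with infinitely many generators treated by Trent
[Tr] and weighted spaces by, among others, Luo [L]. For the second it is
due to Nicolau [Ni]. Our starting point is the following result from [BT].

\begin{theoremb}
Let $H,f_1,f_2,\dots$ be multipliers of the Dirichlet space of
$\mathbb D$. Suppose that the column $F$ is a bounded multiplier and that
$|H|\le|F|$. Then $H^3=\sum f_jg_j$ for some bounded column multiplier
$(g_j)$.
\end{theoremb}

The proofs of these results use boundary values, explicit kernels, or the
complete Pick property, none of which is at hand on a general domain. We
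show that the two Dirichlet algebras nevertheless satisfy the corona
theorem on \emph{every} Riemann surface, Cole's included, and Wolff's
description of the radical on \emph{every} plane domain. We know of no
earlier corona or ideal theorem for either algebra in this generality.

\medskip
Let $R$ be a connected Riemann surface with a base point $o$. We write
$|\cdot|$ for the norm of $\ell^2$, and $F\cdot G=\sum f_jg_j$. For an
analytic map $F:R\to\ell^2$, put
\[
D(F)=\|F'\|_2^2=\int_R|F'|^2\,dA .
\]
The measure $|F'|^2dA$ does not depend on the local coordinate, and neither
does an inequality such as $|G'|\le K|F'|$. The Dirichlet space
$\D=\D(R)$ consists of the analytic functions $h$ with
\[
\|h\|^2=|h(o)|^2+D(h)<\infty ,
\]
and $\D(\ell^2)$ is its $\ell^2$-valued version. Point evaluations on $\D$
are locally uniformly bounded; let $k_x$ be the reproducing kernel. We
denote the multiplier algebra of $\D$ by $\M(R)$, and we set
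$\mathcal B(R)=H^\infty(R)\cap\D$.

Let $\|F\|_\M\in[0,\infty]$ be the norm of the column operator
$h\mapsto hF$ from $\D$ to $\D(\ell^2)$. Testing its adjoint on kernels
gives $\|F\|_\infty\le\|F\|_\M$. The product rule then gives
\begin{equation}\label{mult}
\|hF'\|_2\le2\|F\|_\M\|h\|,\qquad
\|F\|_\M\le\|F\|_\infty+\sup_{\|h\|\le1}\|hF'\|_2 .
\end{equation}

The letter $C$ always denotes an absolute constant, which may change from
line to line. In particular, it never depends on the surface, the base
point, or the number of generators. Our first result is the corona theorem.

\begin{theorem}\label{corona}
Let $R$ be any Riemann surface and let $F:R\to\ell^2$ be analytic, with
$D(F)<\infty$ and $0<\delta\le|F|\le1$ on $R$. Then there is an analytic
$G:R\to\ell^2$ such that
\[
F\cdot G=1,\qquad |G|\le K,\qquad |G'|\le K|F'|\quad\text{on }R,
\]
where $K=(2/\delta)^{C(1+D(F)/\delta^2)}$.
\end{theorem}

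It follows that $D(G)\le K^2D(F)$ and, by \eqref{mult}, that
$\|G\|_\M\le K(1+2\|F\|_\M)$. Thus the evaluations at points of $R$ are
dense in the maximal ideal spaces of both $\M(R)$ and $\mathcal B(R)$.
Theorem \ref{corona} also solves the corona problem in $H^\infty(R)$ itself
for all data with finite Dirichlet integral.

In the plane we obtain an ideal theorem and much better bounds.

\begin{theorem}\label{wolff}
Let $\Omega$ be any plane domain. Let $F:\Omega\to\ell^2$ and
$H:\Omega\to\CC$ be analytic, with $|H|\le|F|\le1$ on $\Omega$.
\begin{itemize}
\item[(a)] If $\|F\|_\M\le1$ and $H\in\M(\Omega)$, then there is an
analytic $G$ with
\[
F\cdot G=H^4,\qquad \|G\|_\M\le C\,(1+\|H\|_\M).
\]
\item[(b)] If $D(F)+D(H)<\infty$, then there is an analytic $G$ with
$D(G)<\infty$ and
\[
F\cdot G=H^4,\qquad \|G\|_\infty\le C\,(1+D(F)+D(H)).
\]
\end{itemize}
\end{theorem}

If $|F|\ge\delta$, we may take $H=\delta$ in (a). So the corona theorem for
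multipliers holds with the single bound $C\delta^{-4}$ on all plane
domains. At the end of the paper we show that planarity cannot be dropped
from Theorem \ref{wolff}, whatever power of $H$ is used, and that the
exponential dependence on $D(F)$ in Theorem \ref{corona} is necessary.

To prove Theorem \ref{wolff} we need a replacement for the commutant
lifting theorem used in [Tr] and [BT]. One is available on every surface.

\begin{theorem}\label{lift}
Let $R$ be any Riemann surface.
\begin{itemize}
\item[(a)] Let $X\subset R$, and let $F:X\to\ell^2$ and $H:X\to\CC$ be any
functions. Suppose that for each $h\in\D$ there is $U\in\D(\ell^2)$ with
$F\cdot U=Hh$ on $X$ and $\|U\|\le K\|h\|$. Then there is an analytic
$G:R\to\ell^2$ with $F\cdot G=H$ on $X$ and $\|G\|_\M\le CK$.
\item[(b)] Every $h\in\D$ is a quotient $\phi/b$, where $\phi,b\in\M(R)$
and $\re b>0$.
\end{itemize}
\end{theorem}

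By (a) and the closed graph theorem, a multiplier $H$ lies in the ideal of
$\M(R)$ generated by $f_1,\dots,f_n$ if and only if
$H\D\subset f_1\D+\dots+f_n\D$. When $F=(1,0,\dots)$, the hypothesis of (a)
says that the kernel $(K^2-H(x)\overline{H(y)})k_y(x)$ is positive on $X$.
So Pick's theorem holds in $\D(R)$ up to an absolute constant.

Part (b) shows that $\M(R)$ is large whenever $\D$ is. It strengthens
Sakai's theorem [Sa] that $\mathcal B(R)$ contains nonconstant functions if
$\D$ does. It also strengthens the theorem of Richter and Shields [RS]
that, on a plane domain, each element of $\D$ is a quotient of two elements
of $\mathcal B(R)$. For complete Pick spaces the corresponding statement is
in [AHMR].

\medskip
Here is the plan, together with the sources of the ideas we borrow. In
Theorem \ref{corona}, a random linear combination of the $f_j$ has finitely
many zeros. Dividing by it gives an explicit analytic solution, which may
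be unbounded. A weak type estimate (Lemma \ref{gauss}) and the Hahn--Banach
theorem then yield a bounded one. This use of duality is modeled on Uy's
construction of Lipschitz analytic functions [U]; the relevance of Uy's
theorem to Dirichlet integrals on Riemann surfaces was observed by Hara
[H].

Lemma \ref{conj} shows that the conjugate of a Dirichlet function is at a
bounded distance from another Dirichlet function. It is a Lipschitz version
of an estimate of Alexander [Ale]. It gives analytic majorants (Lemma
\ref{maj}), and an iteration in the manner of Rubio de Francia [RdF] leads
from these to Theorem \ref{lift}.

Theorem \ref{wolff} is then reduced, as in [BT], to a $\db$ problem, which
we solve in Lemma \ref{dbar}. The supremum estimate there is of Wente's
type and is proved by integrating over level curves, as in [Top]. We use a
circular slit map in place of the Green function, and this is what allows
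us to remove the periods around the holes.

\medskip
We use the following standard facts. For $\rho\in L^1\cap L^\infty(\CC)$,
the Cauchy transform
\[
\widehat\rho(z)=\frac1\pi\int\frac{\rho(w)}{z-w}\,dA(w)
\]
is continuous, with $\db\widehat\rho=\rho$ and
$\partial\widehat\rho=B\rho$. Here $B$ is the Beurling transform. It has
the even kernel $-1/(\pi z^2)$ and a unimodular Fourier multiplier, and it
is of weak type $(1,1)$ on functions with values in a Hilbert space [St,
Ch.~II]. Hence, for finitely many points $w_j$ and Hilbert space vectors
$c_j$,
\begin{equation}\label{weak}
\operatorname{area}\Big\{w:\Big|\sum_j\frac{c_j}{(w-w_j)^2}\Big|>\lambda
\Big\}\le\frac C\lambda\sum_j|c_j| .
\end{equation}
Indeed, spreading a point mass uniformly over a small disk does not change
its transform outside that disk.

A locally bounded sequence of analytic $\ell^2$-valued maps has a
subsequence that converges locally uniformly in each coordinate. We call
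the limit $G$ a \emph{normal limit}. It is analytic and the values converge
weakly, so an equation $F\cdot G=H$ passes to the limit. By Fatou's lemma,
so do upper bounds for $|G|$, $|G'|$ and $D(G)$.

We now turn to the lemmas.

\begin{lemma}\label{gauss}
Let $\zeta_j,e_j,\tau_j$ be finitely many unit vectors in $\CC^n$, and let
$c_j$ be vectors in a Hilbert space with $\sum|c_j|\le1$. Put
\[
S(a)=\sum_jc_j\frac{(a\cdot e_j)(a\cdot\tau_j)}{(a\cdot\zeta_j)^2}.
\]
If $a$ is a standard complex Gaussian vector in $\CC^n$, then
$\mathbb P(|S(a)|>\lambda)\le C/\lambda$ for all $\lambda>0$.
\end{lemma}

\begin{proof}
Let $b$ be an independent copy of $a$. Since $S$ is homogeneous of degree
zero, $S(a+wb)$ has the same distribution as $S(a)$ for each
$w\in\mathbb D$. Fix $a$ and $b$ for the moment. Put
\[
m_j=\max(|a\cdot e_j|,|b\cdot e_j|,|a\cdot\tau_j|,|b\cdot\tau_j|),
\qquad s_j^2=|a\cdot\zeta_j|^2+|b\cdot\zeta_j|^2 .
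\]
Almost surely all $s_j$ are positive. We have $S(a+wb)=\sum c_jr_j(w)$,
where
\[
r_j(w)=\frac{P_j(w)}{(a\cdot\zeta_j+w\,b\cdot\zeta_j)^2}
\]
and $P_j$ is a polynomial of degree at most two whose coefficients are
bounded by $2m_j^2$.

If $|a\cdot\zeta_j|>2|b\cdot\zeta_j|$, then $|r_j|\le Cm_j^2/s_j^2$ on
$\mathbb D$. Otherwise $|b\cdot\zeta_j|^2\ge s_j^2/5$, and the zero $w_j$
of the denominator satisfies $|w_j|\le2$. Expanding $P_j$ about $w_j$, we
see that $r_j$ is a combination of $(w-w_j)^{-2}$, $(w-w_j)^{-1}$ and $1$,
with coefficients bounded by $Cm_j^2/s_j^2$. We apply \eqref{weak} to the
sum of the double poles, and Chebyshev's inequality in $L^1(\mathbb D)$ to
the sum of all other terms. This gives
\[
\operatorname{area}\{w\in\mathbb D:|S(a+wb)|>\lambda\}
\le\frac C\lambda\sum_j|c_j|\,\frac{m_j^2}{s_j^2}.
\]
The expectation of the left side is $\pi\,\mathbb P(|S(a)|>\lambda)$. Since
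$s_j$ is the length of a standard Gaussian vector in $\CC^2$, H\"older's
inequality gives
\[
\E(m_j^2/s_j^2)\le(\E m_j^6)^{1/3}(\E s_j^{-3})^{2/3}\le C.
\qedhere
\]
\end{proof}

\begin{lemma}\label{conj}
For each $f\in\D(R)$ there is an analytic function $f^\sharp$ on $R$ with
\[
|f^\sharp-\bar f|\le4D(f)^{1/2}\quad\text{and}\quad
|(f^\sharp)'|\le C|f'| .
\]
\end{lemma}

\begin{proof}
We may assume that $D(f)=1$. Then $W=f(R)$ is an open set of area at most
$1$. Let
\[
\K=\Big\{\rho\in L^2(\CC):\ \mathbf 1_W\le\rho\le1,\ \int\rho\,dA\le5
\Big\}.
\]
This set is convex and weakly compact. We claim that there is an absolute
constant $C_1$ such that, for each $\nu\in L^1\cap L^2(\CC)$, some
$\rho\in\K$ satisfies
\begin{equation}\label{cz}
\Big|\int\nu\,B\rho\,dA\Big|=\Big|\int\rho\,B\nu\,dA\Big|
\le C_1\|\nu\|_1 .
\end{equation}

Let $\|\nu\|_1=1$, and let $\nu=g+\sum b_j$ be the Calder\'on--Zygmund
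decomposition at height $1$. Thus $\|g\|_2\le2$ and $\sum\|b_j\|_1\le2$.
The $b_j$ have mean zero and are supported on disjoint squares $Q_j$ of
total area at most $1$, and the series converges in $L^2$. The usual kernel
estimate gives
\[
\int_{\CC\setminus2Q_j}|Bb_j|\,dA\le C\|b_j\|_1 .
\]
In particular $Bb_j\in L^1$. The Fourier transforms of $b_j$ and $Bb_j$ are
continuous and have the same modulus, so $\int Bb_j\,dA=0$. Let $\rho$ be
the indicator function of $W\cup\bigcup2Q_j$. Then $\rho\in\K$ and
\[
\Big|\int\rho\,B\nu\,dA\Big|
\le\|\rho\|_2\|g\|_2+\sum_j\Big|\int(1-\rho)\,Bb_j\,dA\Big|\le C_1 ,
\]
which proves the claim.

Suppose that $B\K$ did not meet the closed convex set
$\{\psi\in L^2:|\psi|\le C_1\}$. The separation theorem would give
$\nu\in L^2$ with $\re\int\nu\,B\rho\,dA>C_1\|\nu\|_1$ for all $\rho\in\K$.
Then $\nu\in L^1$, and \eqref{cz} is contradicted. So some $\rho\in\K$ has
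$|B\rho|\le C_1$.

Splitting the Cauchy integral at $|z-w|=1$ gives
$|\widehat\rho|\le2+5/\pi<4$. Since $\rho=1$ on $W$, the function
$\bar w-\widehat\rho(w)$ is analytic there, with derivative $-B\rho$. Take
$f^\sharp=\bar f-\widehat\rho\circ f$.
\end{proof}

\begin{lemma}\label{maj}
There is an absolute constant $\kappa$ with the following property. For
each $h\in\D(\ell^2)$ there is $u\in\D$ such that $\re u\ge|h|$ on $R$,
$u(o)$ is real, and $\|u\|\le\kappa\|h\|$.
\end{lemma}

\begin{proof}
We can always make $u(o)$ real by subtracting $i\im u(o)$. First let $h$ be
scalar, with $\|h\|=1$. Put
\[
p=\frac{h+h^\sharp}2,\qquad q=\frac{h-h^\sharp}{2i}.
\]
Then $h=p+iq$. By Lemma \ref{conj}, $\|p\|,\|q\|\le C$, and $p$ and $q$
take values in the strip $|\im w|\le2$. On this strip
$\re(w^2+9)>|w|^2$. So the principal root $s(w)=\sqrt{w^2+9}$ satisfies
\[
\re s(w)\ge\big(\re(w^2+9)\big)^{1/2}\ge|w|,\qquad
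|s'(w)|=|w/s(w)|\le1 .
\]
Hence $u=s(p)+s(q)$ has the required properties.

Next let $h=(h_1,\dots,h_n)$. For $\varepsilon\in\{-1,1\}^n$, let
$u_\varepsilon$ be the function just constructed for $\varepsilon\cdot h$.
Averaging over $\varepsilon$ and using Khinchine's inequality, we get
\[
|h|\le C\,\E|\varepsilon\cdot h|\le C\re\E u_\varepsilon,\qquad
\|\E u_\varepsilon\|\le C\,\E\|\varepsilon\cdot h\|\le C\|h\| .
\]
So a fixed multiple of $\E u_\varepsilon$ will do. For general $h$, apply
this to the first $n$ coordinates and take a normal limit.
\end{proof}

\begin{lemma}\label{quot}
Let $T:\D\to\D(\ell^2)$ be a bounded linear operator. Consider the
quotients $Tu/u$, where $u\in\D$, $\re u>0$ and $u(o)$ is real. Some normal
limit $G$ of convex combinations of these quotients satisfies
$\|G\|_\M\le C\|T\|$.
\end{lemma}

\begin{proof}
We may assume that $\|T\|=1$. Let $h\in\D(\ell^2)$ with $\|h\|\le1$. Apply
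Lemma \ref{maj} to $(1,h)$ to get $u_0$, and inductively to $Tu_l$ to get
$u_{l+1}$. Then $\|u_l\|\le\sqrt2\,\kappa^{l+1}$. The sum
\[
u=\sum_{l=0}^\infty(2\kappa)^{-l}u_l
\]
satisfies $\|u\|\le3\kappa$ and $\re u\ge\max(1,|h|)$, and
\[
|Tu|\le\sum_{l=0}^\infty(2\kappa)^{-l}\re u_{l+1}\le2\kappa\re u .
\]
Put $G_h=Tu/u$. Since $uG_h'=(Tu)'-u'G_h$, we have
\begin{equation}\label{one}
|G_h|\le2\kappa,\qquad
\int_R|h|^2|G_h'|^2\,dA\le9\kappa^2(1+2\kappa)^2=:C_2 .
\end{equation}

It remains to remove the dependence on $h$. Let $\K$ be the closed convex
hull of those quotients that are bounded by $2\kappa$, in the topology of
locally uniform convergence of each coordinate. It is compact and
metrizable. For a scalar $h$ with $\|h\|\le1$ and a compact $X\subset R$,
the function
\[
\Psi_{h,X}(G)=\int_X|h|^2|G'|^2\,dA
\]
is finite, convex and lower semicontinuous on $\K$. Take finitely many
pairs $(h_i,X_i)$, and weights $t_i\ge0$ with sum $1$. Applying \eqref{one}
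to the vector $(\sqrt{t_i}\,h_i)_i$ shows that
$\min_\K\sum t_i\Psi_{h_i,X_i}\le C_2$. By the minimax theorem [Si],
\[
\min_\K\max_i\Psi_{h_i,X_i}
=\max_t\min_\K\sum_it_i\Psi_{h_i,X_i}\le C_2 .
\]
Thus the compact sets $\{\Psi_{h,X}\le C_2\}$ have the finite intersection
property. If $G$ lies in all of them, then
$\|G\|_\M\le2\kappa+C_2^{1/2}$ by \eqref{mult}.
\end{proof}

The last lemma is where planarity enters.

\begin{lemma}\label{dbar}
Let $\Omega$ be a bounded plane domain whose boundary consists of finitely
many disjoint smooth Jordan curves. Let $f$ be analytic and $\omega$ smooth
in a neighborhood of $\overline\Omega$. Then there is
$\beta\in C^\infty(\Omega)$ with $\db\beta=\omega\overline{f'}$ and
\[
\|\beta\|_\infty+\|\partial\beta\|_2
\le C\big(\|\omega f'\|_2+\|\nabla\omega\|_2\|f'\|_2\big).
\]
All norms are taken over $\Omega$, and $C$ does not depend on $\Omega$.
\end{lemma}

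\begin{proof}
Let $\Gamma_0$ be the outer boundary curve and $\Gamma_1,\dots,\Gamma_m$
the others. For $l\ge1$, choose a smooth $\psi_l$ equal to $1$ near
$\Gamma_l$ and to $0$ near the other curves. Put
\[
V=W^{1,2}_0(\Omega)+\operatorname{span}\{\psi_1,\dots,\psi_m\}.
\]
Each $\psi\in V$ extends by constants to a compactly supported element of
$W^{1,2}(\CC)$. Therefore $\|\partial\psi\|_2=\|\db\psi\|_2$, and by
Poincar\'e's inequality $\db V$ is closed in $L^2(\Omega)$. Write
\[
\omega\overline{f'}=\db\eta+r,\qquad\eta\in V,\quad r\perp\db V .
\]
Then $\|\partial\eta\|_2$ and $\|r\|_2$ are at most $\|\omega f'\|_2$.

We have $\int\bar r\,\db\psi\,dA=0$ for all $\psi\in V$. Taking
$\psi\in C_c^\infty(\Omega)$ shows that $\bar r$ is analytic. Taking
$\psi=\psi_l$ and using Stokes' theorem shows that $\bar r\,dz$ has period
zero around the $l$-th hole. These periods are the only ones, so
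$\bar r=g'$ for a single-valued $g\in\D(\Omega)$. Thus
\begin{equation}\label{hodge}
\db\eta\,d\bar z=\omega\,d\bar f-d\bar g .
\end{equation}
Moreover $\partial\db\eta=\partial(\omega\overline{f'})$ is smooth on
$\overline\Omega$. By regularity for the Dirichlet problem, $\eta$ is
smooth in $\Omega$ and continuous on $\overline\Omega$. It is constant on
each $\Gamma_l$ and zero on $\Gamma_0$.

We claim that
\begin{equation}\label{wente}
\pi\,|\eta(x)-\eta(y)|\le\|\nabla\omega\|_2\|f'\|_2
\qquad(x,y\in\Omega).
\end{equation}
Let $x\ne y$. There is a conformal map of $\Omega$ onto the Riemann sphere
minus finitely many disjoint arcs of circles centered at $0$, which sends
$x$ to $0$ and $y$ to $\infty$ [Ne, Ch.~VII]. We transfer all functions to
the slit domain and use the coordinates $e^{t+i\theta}$ there. Since $\eta$
has a constant boundary value on each slit, it extends continuously to the
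whole sphere. So
\[
\mu(t)=\int_0^{2\pi}\eta(e^{t+i\theta})\,d\theta
\]
is continuous, with $\mu(-\infty)=2\pi\eta(x)$ and
$\mu(+\infty)=2\pi\eta(y)$.

For all but finitely many $t$, the circle of radius $e^t$ misses the slits.
Near such a circle, the $d\theta$ component of \eqref{hodge} reads
\[
\tfrac12(\eta_\theta-i\eta_t)=\omega\bar f_\theta-\bar g_\theta .
\]
Integrate this over the circle. The terms $\eta_\theta$ and
$\bar g_\theta$ contribute nothing. Since $\int\bar f_\theta\,d\theta=0$,
we may also subtract from $\omega$ its mean over the circle. Wirtinger's
inequality then gives
\[
|\mu'(t)|\le2\Big(\int_0^{2\pi}|\omega_\theta|^2d\theta\Big)^{1/2}
\Big(\int_0^{2\pi}|f_\theta|^2d\theta\Big)^{1/2}.
\]
Now integrate in $t$. The Cauchy--Schwarz inequality and the conformal
invariance of the Dirichlet integral give \eqref{wente}.

Letting $y$ tend to $\Gamma_0$, we obtain
$\pi\|\eta\|_\infty\le\|\nabla\omega\|_2\|f'\|_2$. Finally, put
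\[
\beta=\eta+\bar g-g^\sharp .
\]
Then $\db\beta=\db\eta+r=\omega\overline{f'}$ and
$\partial\beta=\partial\eta-(g^\sharp)'$. Since
$\|g'\|_2\le\|\omega f'\|_2$, the required bounds follow from Lemma
\ref{conj}.
\end{proof}

With the lemmas in hand, we prove the three theorems.

\begin{proof}[Proof of Theorem \ref{corona}]
Assume first that $F$ takes values in $\CC^n$ and that $F'$ has no zeros.
Fix a compact set $X\subset R$. We will find an analytic solution of
$F\cdot G=1$ on $R$ that satisfies the two estimates on $X$.

Let $a$ be a standard complex Gaussian vector in $\CC^n$. Almost surely
$a\cdot F\not\equiv0$, and the counting measure of its zeros is
$\frac1{2\pi}\Delta\log|a\cdot F|$. By unitary invariance,
$\E\log|a\cdot F|-\log|F|$ is constant. So the expected number of zeros on
$R$, with multiplicity, is
\[
\frac1{2\pi}\int_R\Delta\log|F|\,dA
\le\frac1\pi\int_R\frac{|F'|^2}{|F|^2}\,dA\le\frac{D(F)}{\pi\delta^2}.
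\]
Let $N=\lceil D(F)/\delta^2\rceil$, and call $a$ \emph{good} if $a\cdot F$
has at most $N$ zeros. By Chebyshev's inequality, $a$ is good with
probability at least $1/2$.

Let $a$ be good, and let $x_1,\dots,x_m$ be the zeros, repeated according
to multiplicity. Put $y_i=\overline{F(x_i)}/|F(x_i)|^2$ for $i\le m$, and
$y_i=0$ for $m<i\le N$. For $\zeta\in\CC^n$ define
\[
p_a(\zeta)=\prod_{i=1}^N(1-y_i\cdot\zeta),\qquad
q_a(\zeta)=\sum_{i=1}^Ny_i\prod_{l<i}(1-y_l\cdot\zeta).
\]
Then $p_a(\zeta)+\zeta\cdot q_a(\zeta)=1$, and the $i$-th factor of
$p_a(F)$ vanishes at $x_i$ for $i\le m$. Therefore
\[
G_a=q_a(F)+\frac{p_a(F)}{a\cdot F}\,a
\]
is analytic on $R$ and satisfies $F\cdot G_a=1$.

We have $|y_i|\le1/\delta$. So on the closed unit ball, $p_a$, $q_a$ and
their derivatives in unit directions are bounded by $M=N^2(2/\delta)^N$. We
can also separate the variables in $p_a$. Namely,
$p_a(\zeta)=P_a\cdot V(\zeta)$, where
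\[
P_a=\bigotimes_{i=1}^N\sqrt2\,(1,-y_i),\qquad
V(\zeta)=2^{-N/2}(1,\zeta)^{\otimes N}.
\]
In the Hilbert space $(\CC^{n+1})^{\otimes N}$ we have $|P_a|\le M$, and
$|V(\zeta)|\le1$ for $|\zeta|\le1$.

Consider the triples $(x,v,e)$, where $x\in X$, $v$ is a tangent vector at
$x$ with $|dF(v)|=1$, and $e$ is a unit vector in $\CC^n$. Let $Y$ be the
disjoint union of two copies of this compact metrizable set. For an
analytic $G:R\to\CC^n$, define $\widetilde G\in C(Y)$ to be $e\cdot G(x)$
on the first copy and $e\cdot dG(v)$ on the second. Then
\[
\|\widetilde G\|_{C(Y)}=\max_X\max\big(|G|,\,|G'|/|F'|\big).
\]

Let $\nu$ be a measure on $Y$ with finitely many atoms $(x_j,v_j,e_j)$,
whose masses $\nu_j$ satisfy $\sum|\nu_j|\le1$. Put $\zeta_j=F(x_j)$ and
$\tau_j=dF(v_j)$. Differentiating the formula for $G_a$, we find for almost
every good $a$ that
\begin{align*}
\Big|\int\widetilde G_a\,d\nu\Big|
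&\le M\sum_j|\nu_j|\Big(1+\frac{|a\cdot e_j|}{|a\cdot\zeta_j|}\Big)\\
&\quad+M\,\Big|\sideset{}{'}\sum_j\nu_jV(\zeta_j)
\frac{(a\cdot e_j)(a\cdot\tau_j)}{(a\cdot\zeta_j)^2}\Big| .
\end{align*}
Here the primed sum runs over the atoms in the second copy.

The right side is defined for almost every $a$, good or not. By H\"older's
inequality with exponents $3$ and $3/2$, the first sum has expectation at
most $C/\delta$. Lemma \ref{gauss} applies to $\delta^2$ times the second
sum, with the unit vectors $\zeta_j/|\zeta_j|$ and with
$c_j=\delta^2\nu_jV(\zeta_j)/|\zeta_j|^2$. So with probability at least
$3/4$ the right side is at most $K_0=CM/\delta^2$. Hence there is a set of
good vectors $a$, of probability at least $1/4$, on which
\begin{equation}\label{median}
\Big|\int\widetilde G_a\,d\nu\Big|\le K_0 .
\end{equation}

Now let $\nu$ be any complex measure on $Y$ of norm at most $1$. It is the
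weak-$*$ limit of a sequence of finitely supported measures of norm at most
$1$. The corresponding sets of good vectors all have probability at least
$1/4$, so some $a$ belongs to infinitely many of them. As $\widetilde G_a$
is continuous, \eqref{median} holds for $\nu$ and this $a$.

It follows that the convex set $\{\widetilde G:F\cdot G=1\}$ meets the open
ball of radius $2K_0$ in $C(Y)$. Otherwise the Hahn--Banach theorem would
give a measure $\nu$ of norm $1$ with $\re\int\widetilde G\,d\nu\ge2K_0$
for every solution $G$, contrary to \eqref{median}. We have found a
solution with $|G|\le2K_0$ and $|G'|\le2K_0|F'|$ on $X$.

We pass to the general case. If $F$ is constant, take $G=\bar F/|F|^2$.
Otherwise the zero set $Z$ of $F'$ is discrete. Exhaust $R\setminus Z$ by
relatively compact domains $R_l$ with $\overline{R_l}\subset R_{l+1}$. For
$n$ large, depending on $l$, the map $F_n=(f_1,\dots,f_n)$ satisfies
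$|F_n|\ge\delta/2$ and $F_n'\ne0$ on $R_{l+1}$. Apply the first part to
$F_n$ on $R_{l+1}$, with $X=\overline{R_l}$, and extend the solution by
zero coordinates. This gives $G_l$ with
\[
F\cdot G_l=1,\qquad|G_l|\le K,\qquad|G_l'|\le K|F'|\quad\text{on }R_l,
\]
where $K=(2/\delta)^{C(1+D(F)/\delta^2)}$. A normal limit of the $G_l$ has
the same properties on $R\setminus Z$. Being bounded, it extends
analytically across $Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lift}]
For (a), let $Th$ be the solution $U\in\D(\ell^2)$ of $F\cdot U=Hh$ on $X$
that is orthogonal to all solutions of the homogeneous equation. Then $T$
is linear and $\|T\|\le K$. Each quotient in Lemma \ref{quot} satisfies
$F\cdot(Tu/u)=H$ on $X$. So does the map $G$ supplied by that lemma.

For (b), take $Tu=u(o)\,(1,h,0,\dots)$. Each quotient has the form
$(b,bh,0,\dots)$, with $\re b\ge0$ and $b(o)=1$. This form is preserved by
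convex combinations and by normal limits. So Lemma \ref{quot} gives such a
$b$ with $b,bh\in\M(R)$, and $\re b>0$ by the minimum principle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{wolff}]
We may assume that $F\not\equiv0$, so that its zero set $Z$ is discrete. In
both (a) and (b) we have $D(F)<\infty$. Let $h\in\D$ be such that
\[
\Lambda=\|h'\|_2+\|hF'\|_2+\|hH'\|_2<\infty ,
\]
and put $L=1+\|F'\|_2$. We will find an analytic $U:\Omega\to\ell^2$ with
\begin{equation}\label{goal}
F\cdot U=H^4h,\qquad|U|\le|h|+C\Lambda L,\qquad
\|U'\|_2\le C\Lambda L^2 .
\end{equation}

On $\Omega\setminus Z$ define
\[
\omega=\frac{hH^4\,\bar F}{|F|^4},\qquad\Phi=|F|^2\omega .
\]
Then $F\cdot\Phi=H^4h$. Since $|H|\le|F|\le1$, we have
$|\omega|,|\Phi|\le|h|$ and
\begin{equation}\label{grad}
|\nabla\omega|+|\partial\Phi|\le C\big(|h'|+|h||F'|+|h||H'|\big).
\end{equation}
Differentiating $\bar f_i/|F|^2$ gives
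\begin{equation}\label{koszul}
\db\Phi_i=\sum_jf_j\big(\omega_j\overline{f_i'}-\omega_i\overline{f_j'}
\big).
\end{equation}

Let $\Omega'$ be a smoothly bounded domain that is relatively compact in
$\Omega\setminus Z$. Use Lemma \ref{dbar} to solve
$\db\beta_{ij}=\omega_j\overline{f_i'}$ on $\Omega'$ for each pair $i,j$.
Squaring the estimates and summing, we get
\begin{equation}\label{hs}
\sum_{i,j}\big(\|\beta_{ij}\|_\infty^2+\|\partial\beta_{ij}\|_2^2\big)
\le C\big(\|hF'\|_2^2+\|\nabla\omega\|_2^2\|F'\|_2^2\big)
\le C\Lambda^2L^2 .
\end{equation}
Set
\[
U_i=\Phi_i-\sum_j(\beta_{ij}-\beta_{ji})f_j .
\]
By \eqref{hs} the series converges uniformly, so it may be differentiated
term by term in the sense of distributions. By \eqref{koszul}, $U_i$ is
analytic. The matrix $(\beta_{ij}-\beta_{ji})$ is antisymmetric and
Hilbert--Schmidt, so $F\cdot U=F\cdot\Phi=H^4h$. Writing $|\beta|$ and
$|\partial\beta|$ for Hilbert--Schmidt norms, we have
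\[
|U|\le|h|+2|\beta|,\qquad
|U'|\le|\partial\Phi|+2|\partial\beta|+2|\beta||F'| .
\]
Together with \eqref{grad} and \eqref{hs}, this gives \eqref{goal} on
$\Omega'$, with constants independent of $\Omega'$. Let $\Omega'$ exhaust
$\Omega\setminus Z$ and take a normal limit. It is bounded near each point
of $Z$, so it extends analytically to $\Omega$. This proves \eqref{goal}.

Part (b) is the case $h=1$. In part (a) we have $L\le2$, and \eqref{mult}
gives $\Lambda\le(3+2\|H\|_\M)\|h\|$ for every $h\in\D$. Hence
$\|U\|\le C(1+\|H\|_\M)\|h\|$. Theorem \ref{lift}(a), applied to $F$ and
$H^4$, completes the proof.
\end{proof}

The description of radicals now carries over to all plane domains.

\begin{theorem}
Let $\Omega$ be any plane domain, let $\mathcal A$ be $\M(\Omega)$ or
$\mathcal B(\Omega)$, and let $H,f_1,\dots,f_n\in\mathcal A$. Then $H$ lies
in the radical of the ideal of $\mathcal A$ generated by the $f_j$ if and
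only if there are $m\in\mathbb N$ and $C_0<\infty$ with
\[
|H|^m\le C_0\sum_{j=1}^n|f_j|^2\quad\text{on }\Omega .
\]
\end{theorem}

\begin{proof}
If $H^l=F\cdot G$, then $|H|^{2l}\le\|G\|_\infty^2|F|^2$. Conversely, the
inequality gives $|H^m|\le C_0\|F\|_\infty|F|$. Theorem \ref{wolff},
applied to suitable constant multiples of $F$ and $H^m$, puts $H^{4m}$ in
the ideal.
\end{proof}

The gap between the bounds in Theorems \ref{corona} and \ref{wolff} is
real. The following surfaces are in the spirit of Cole's example and of its
variants in [O].

\begin{proposition}
For $N\ge2$ let
\[
R_N=\{(z,w)\in\CC^2:\ z^N+w^N=1,\ |w|<2\},
\]
with $o=(0,1)$, and let $F=(z,w)$. Then $1/2\le|F|\le4$,
$D(F)\le13\pi N$ and $\|F\|_\M\le CN$. Every analytic solution of
$F\cdot G=1$ satisfies $\|G\|_\infty\ge(2^N-1)/2$.
\end{proposition}

\begin{proof}
The surface is a connected $N$-sheeted covering of $|w|<2$, totally
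branched over the $N$-th roots of unity. We have $|z|<3$ and
$\max(|z|,|w|)^N\ge1/2$, and each coordinate takes each value at most $N$
times. This gives the bounds for $|F|$ and $D(F)$.

Suppose that $zg_1+wg_2=1$, and let $\phi(w)$ be the mean of $g_2$ over the
fiber above $w$. Then $1-w\phi(w)$ is analytic for $|w|<2$, equals $1$ at
the origin, and vanishes at the $N$-th roots of unity. By Jensen's formula
its supremum is at least $2^N$. Hence $1+2\|g_2\|_\infty\ge2^N$.

It remains to estimate $\|F\|_\M$. Let $\|h\|\le1$, and let $\sigma(w)$ be
the sum of $|h|^2$ over the fiber above $w$, with multiplicity. Then
$\sigma$ is subharmonic, $\sigma(1)\le N$, and $\Delta\sigma$ is the image
of the measure $4|h'|^2dA$. The Green function of $|w|<2$ with pole at $1$
is at most $\log(3/|w-1|)$. So the least harmonic majorant $P$ of $\sigma$
satisfies
\[
P(1)\le N+\frac2\pi\int_{R_N}|h'|^2\log\frac3{|w-1|}\,dA .
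\]
Where $|w-1|\ge1/N$, the logarithm is at most $\log3N$. The rest of $R_N$
is a unit disk in a coordinate $\tau$ with $\tau^N=N(w-1)$, and there the
logarithm equals $\log3N+N\log(1/|\tau|)$. Expanding $h$ in powers of
$\tau$ shows that the integral of $|h'|^2\log(1/|\tau|)$ over this disk is
at most $D(h)$. Hence $P(1)\le CN$.

By Harnack's inequality, $P\le CN$ for $|w|\le3/2$. So the part of
$\|hF'\|_2^2$ that lies over $|w|\le3/2$ is at most $CN\,D(F)\le CN^2$. For
$|w|>3/2$ we have $|z|^N\ge|w|^N/2$, so $|dz/dw|=|w/z|^{N-1}\le2$. The
remaining part is therefore at most $5\int P\,dA=20\pi P(0)\le CN$. Now
apply \eqref{mult}.
\end{proof}

Applied to $F/4$, the Proposition shows that the constant in Theorem
\ref{corona} must grow exponentially with $D(F)$, already for $\delta=1/8$.
Next take the data $F/(CN)$ and the constant function $H=1/(2CN)$. They
satisfy all the hypotheses of Theorem \ref{wolff} except planarity. Yet for
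each fixed $m$, every solution with right side $H^m$ has supremum at least
$c_mN^{1-m}2^N$, where $c_m>0$. So there is no power of $H$ for which the
bounds of Theorem \ref{wolff} hold on all Riemann surfaces.

\medskip
On the disk, Theorem B gives the cube where Theorem \ref{wolff} gives the
fourth power. We needed the extra factor of $H$ only to obtain the bound
for $\nabla\omega$ in \eqref{grad}. We do not know whether the cube
suffices on every plane domain.

\begin{thebibliography}{AHMR}

\bibitem[AHMR]{AHMR} A. Aleman, M. Hartz, J. McCarthy and S. Richter,
\emph{The Smirnov class for spaces with the complete Pick property},
J. London Math. Soc. \textbf{96} (2017), 228--242.

\bibitem[Ale]{Ale} H. Alexander, \emph{Projections of polynomial hulls},
J. Funct. Anal. \textbf{13} (1973), 13--19.

\bibitem[All]{All} N. Alling, \emph{A proof of the corona conjecture for
finite open Riemann surfaces}, Bull. Amer. Math. Soc. \textbf{70} (1964),
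110--112.

\bibitem[BT]{BT} D. Banjade and T. Trent, \emph{Wolff's problem of ideals
in the multiplier algebra on Dirichlet space}, Complex Anal. Oper. Theory
\textbf{8} (2014), 1707--1721.

\bibitem[BD]{BD} D. Barrett and J. Diller, \emph{A new construction of
Riemann surfaces with corona}, J. Geom. Anal. \textbf{8} (1998), 341--347.

\bibitem[Be]{Be} M. Behrens, \emph{The maximal ideal space of algebras of
bounded analytic functions on infinitely connected domains}, Trans. Amer.
Math. Soc. \textbf{161} (1971), 359--379.

\bibitem[C]{C} L. Carleson, \emph{Interpolations by bounded analytic
functions and the corona problem}, Ann. of Math. \textbf{76} (1962),
547--559.

\bibitem[Ga]{Ga} T. Gamelin, \emph{Uniform Algebras and Jensen Measures},
Cambridge University Press, 1978.

\bibitem[G]{G} J. Garnett, \emph{Bounded Analytic Functions}, Academic
Press, 1981.

\bibitem[GJ]{GJ} J. Garnett and P. Jones, \emph{The corona theorem for
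Denjoy domains}, Acta Math. \textbf{155} (1985), 27--40.

\bibitem[H]{H} M. Hara, \emph{Analytic functions with finite Dirichlet
integrals}, J. Math. Soc. Japan \textbf{34} (1982), no.~2.

\bibitem[HN]{HN} M. Hara and M. Nakai, \emph{Corona theorem with bounds for
finitely sheeted disks}, T\^ohoku Math. J. \textbf{37} (1985), 225--240.

\bibitem[L]{L} S. Luo, \emph{Corona theorem for the Dirichlet-type space},
arXiv:2309.12850.

\bibitem[Ne]{Ne} Z. Nehari, \emph{Conformal Mapping}, McGraw-Hill, 1952.

\bibitem[Ni]{Ni} A. Nicolau, \emph{The corona property for bounded analytic
functions in some Besov spaces}, Proc. Amer. Math. Soc. \textbf{110}
(1990), 135--140.

\bibitem[O]{O} B.-G. Oh, \emph{An explicit example of Riemann surfaces with
large bounds on corona solutions}, arXiv:1307.8028.

\bibitem[RS]{RS} S. Richter and A. Shields, \emph{Bounded analytic
functions in the Dirichlet space}, Math. Z. \textbf{198} (1988), 151--159.

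\bibitem[RdF]{RdF} J. L. Rubio de Francia, \emph{Factorization theory and
$A_p$ weights}, Amer. J. Math. \textbf{106} (1984), 533--547.

\bibitem[Sa]{Sa} M. Sakai, \emph{Analytic functions with finite Dirichlet
integrals on Riemann surfaces}, Acta Math. \textbf{142} (1979), 199--220.

\bibitem[Si]{Si} M. Sion, \emph{On general minimax theorems}, Pacific J.
Math. \textbf{8} (1958), 171--176.

\bibitem[St]{St} E. Stein, \emph{Singular Integrals and Differentiability
Properties of Functions}, Princeton University Press, 1970.

\bibitem[To]{To} V. Tolokonnikov, \emph{The corona theorem in algebras of
bounded analytic functions}, Amer. Math. Soc. Transl. (2) \textbf{149}
(1991), 61--95.

\bibitem[Top]{Top} P. Topping, \emph{The optimal constant in Wente's
$L^\infty$ estimate}, Comment. Math. Helv. \textbf{72} (1997), 316--328.

\bibitem[T]{T} S. Treil, \emph{Estimates in the corona theorem and ideals
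of $H^\infty$: a problem of T.~Wolff}, J. Anal. Math. \textbf{87} (2002),
481--495.

\bibitem[Tr]{Tr} T. Trent, \emph{A corona theorem for multipliers on
Dirichlet space}, Integral Equations Operator Theory \textbf{49} (2004),
123--139.

\bibitem[U]{U} Nguyen Xuan Uy, \emph{Removable sets of analytic functions
satisfying a Lipschitz condition}, Ark. Mat. \textbf{17} (1979), 19--27.

\end{thebibliography}

\end{document}
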